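\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\ep{\varepsilon}
\DeclareMathOperator{\key}{key}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\hi}{hi}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\base}{base}
\DeclareMathOperator{\capa}{cap}

\title{An online quantile summary in
$(\frac12+o(1))\frac1\ep\log_2\log\frac1\delta$ items,\\
and a matching lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quantile summary reads a stream of $n$ items. Given a rank, it returns an item
whose rank is within $\ep n$ of the request, except with probability $\delta$.

We determine how many items such a summary must store in the comparison model,
including the leading constant. With $\Lambda=\min\{\ep n,\ln\frac1\delta\}$,
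the answer is $(\frac12+o(1))\frac1\ep\log_2\Lambda$ whenever $\ep\to0$ and
$\Lambda\to\infty$. This sharpens the randomized bounds of Felber and Ostrovsky
(RANDOM 2015) and of Karnin, Lang, and Liberty (FOCS 2016) to an asymptotic
formula. For $\delta=0$ it improves the deterministic bound
$(2+o(1))\frac1\ep\log\ep n$ of Gribelyuk, Sawettamalya, Wu, and Yu (PODS 2024)
and shows that the optimal constant is $\frac12$. The lower bound holds however
slowly $\delta$ tends to zero.
\end{abstract}

\section{Introduction}

A quantile summary is a small data structure from which the order statistics of
a large dataset can be approximately recovered. We work in the setting of Felber
and Ostrovsky \cite{FO}. Items $x_1,x_2,\ldots$ from an infinite ordered domain
arrive one per timestep, and the length of the stream is not announced. The
summary may store, discard, and compare items, and it answers a query with a
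stored item. Anything else it remembers is a function of its coins and of the
outcomes of its comparisons. We assume that items are distinct, breaking ties by
arrival time.

Formally, let $X_t=x_1\ldots x_t$, and let the rank $R(y,X_t)$ be the number of
items of $X_t$ that are at most $y$. Let $0<\ep\le1/2$ and $0\le\delta\le1/3$.
An \emph{$(\ep,\delta)$-summary} has the following property. For every fixed
stream, time $t$, and integer $1\le\rho\le t$, its answer $y$ to the query
$\rho$ satisfies
\[
P\bigl(|R(y,X_t)-\rho|>\ep t\bigr)\le\delta .
\]
Its \emph{size} is the number of items it holds between timesteps, in the worst
case over streams and coins. Let $s^*(\ep,\delta,n)$ be the least size of an
$(\ep,\delta)$-summary for streams of length at most $n$. We write $\log$ for
$\log_2$ and $z^+$ for $\max\{z,0\}$. All constants hidden by $O(\cdot)$ are
absolute.

\subsection{Previous work}

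Building on an idea of Manku, Rajagopalan, and Lindsay \cite{MRL}, Felber and
Ostrovsky \cite{FO} feed a sample of the stream into a deterministic summary.
They obtain size $O(\frac1\ep\log\frac1\ep)$ with
$\delta=e^{-\mathrm{poly}(1/\ep)}$. Karnin, Lang, and Liberty \cite{KLL} put a
chain of randomized buffers between the sampler and the deterministic summary,
and obtain size $O(\frac1\ep\log\log\frac1\delta)$.

Both papers use the deterministic summary of Greenwald and Khanna \cite{GK},
whose size is at most $\frac{11}{2\ep}\log 2\ep n$. Assadi, Joshi, Prabhu, and
Shah \cite{AJPS} extended it to weighted items. The smallest constant we know of
is due to Gribelyuk, Sawettamalya, Wu, and Yu \cite{GSWY}, whose summary stores
$(2+o(1))\frac1\ep\log\ep n$ items. Outside the comparison model, Gupta,
Singhal, and Wu \cite{GSW} showed that $O(1/\ep)$ words suffice for integers
from a bounded universe.

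For deterministic comparison-based summaries, Hung and Ting \cite{HT} proved a
lower bound of $\Omega(\frac1\ep\log\frac1\ep)$, and Cormode and Vesel\'y
\cite{CV} raised it to $\Omega(\frac1\ep\log\ep n)$. The randomized lower bounds
in \cite{KLL,CV} are deduced from these by taking $\delta<1/n!$ and fixing the
coins. That reduction gives nothing beyond $\Omega(1/\ep)$ when
$\delta\ge e^{-1/\ep}$.

\subsection{Our results}

Throughout, $\Lambda=\Lambda_n=\min\{\ep n,\ln(1/\delta)\}$, where
$\ln(1/0)=\infty$.

\begin{theorem}\label{thm:main}
If $\ep\to0$ and $\Lambda\to\infty$, at any relative rates, then
\[
s^*(\ep,\delta,n)=\Bigl(\frac12+o(1)\Bigr)\frac1\ep\log\Lambda .
\]
\end{theorem}

In the regime of \cite{FO}, where $\delta=\exp(-\ep^{-a})$ for a constant $a>0$
and the stream is unbounded, the optimal size is therefore
$(\frac a2+o(1))\frac1\ep\log\frac1\ep$. Theorem \ref{thm:main} follows from two
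quantitative statements.

\begin{theorem}\label{thm:upper}
For every integer $M\ge8$ there is an online $(\ep,\delta)$-summary whose size
at every time $t$ is at most
\[
\bigl(1+O(1/M)\bigr)\frac{\log(2+\Lambda_t)}{2\ep}+O\Bigl(\frac{M^7}{\ep}\Bigr).
\]
Its memory in words is at most a constant times this bound. It is deterministic
when $\delta=0$.
\end{theorem}

Taking $M=\max\{8,\lceil\log^{1/8}\Lambda\rceil\}$ gives size
$\frac1{2\ep}(\log\Lambda+O(\log^{7/8}\Lambda))$ for $\Lambda\ge2$. When
$\delta>0$ one can choose $M$ from $\delta$ alone, and get this bound with
$\Lambda=\ln(1/\delta)$ on streams of every length.

\begin{theorem}\label{thm:lower}
If $\ep\le1/16$ and $\Lambda$ exceeds an absolute constant, then
\[
s^*(\ep,\delta,n)\ge\frac{(1-4\sqrt\ep)\log\Lambda-2\log\log\Lambda-O(1)}{2\ep},
\]
even if memory other than stored items is unlimited.
\end{theorem}

In section \ref{sec:det} we build a deterministic summary for weighted items,
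which is the main part of the work. In section \ref{sec:online} we feed it a
randomly thinned stream and prove theorem \ref{thm:upper}. Section
\ref{sec:lower} proves theorem \ref{thm:lower} and can be read independently.
Section \ref{sec:disc} compares the methods with earlier ones and lists what is
left open.

\section{A deterministic weighted summary}\label{sec:det}

The summary keeps an integer \emph{level} $D$ that bounds its uncertainty about
ranks. Suppose it raises the level only when it holds more than $s$ items. Then
$sD$ is at most the sum of the lifetimes of the stored items, measured in
levels. Our goal is to make this sum about $n\log D$. For $D=2\ep n$ that gives
$s\approx\frac1{2\ep}\log\ep n$.

If all items arrived at once, this would be easy. We would pair adjacent gaps of
length $L$ into gaps of length $2L$ at level $2L$. That deletes $n/2L$ items of
lifetime $2L$, so each doubling costs $n$. The difficulty is that new items land
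inside old gaps and spoil the pairing. We give each gap a small reserve with
which to absorb them. A gap is disturbed only when its reserve is used up, and
each item uses the reserve of only one gap. As a result the total damage, over
all scales together, is linear in $n$.

\subsection{Markers and gaps}

The input is a sequence of distinct items $z$ with positive integer weights
$\omega$. Let $W({\le}y)$ and $W({<}y)$ be the total weights received so far
that are at most $y$ and less than $y$. As in \cite{GK}, we store items together
with bounds on their ranks. A \emph{marker} $v$ consists of an item $\key(v)$
and integers $\lo(v)\le\hi(v)$ such that
\begin{equation}\label{eq:valid}
\lo(v)\le W({\le}\key(v)),\qquad \hi(v)\ge W({<}\key(v)).
\end{equation}
The markers form a list along which $\key$, $\lo$, and $\hi$ are nondecreasing.
The first and last markers are permanent and have keys $-\infty$ and $+\infty$.
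The others are \emph{inner} markers. The quantity $\Delta(v)=\hi(v)-\lo(v)$ will
never change after $v$ is created. For $u$ before $w$ put
\[
\len(u,w)=\frac{\lo(w)-\lo(u)+\hi(w)-\hi(u)}2,\qquad
\base(u,w)=\frac{\Delta(u)+\Delta(w)}2 .
\]
Lengths add along the list, and
\begin{equation}\label{eq:lip}
\hi(w)-\lo(u)=\base(u,w)+\len(u,w),\qquad |\Delta(u)-\Delta(w)|\le2\len(u,w).
\end{equation}

A \emph{gap} is a pair of consecutive markers. It is \emph{open} if their keys
differ. Each gap $G$ has a \emph{class} $j\ge0$ and a \emph{capacity}
$\capa(G)$, both fixed when it is created. Class $j$ is \emph{special} if $M^2$
divides $j+1$, and \emph{ordinary} otherwise. Put $a_j=M$ for special $j$ and
$a_j=2$ for ordinary $j$. Define scales $L_j$ and reserves $r_j$ by
\[
L_0=M^3,\quad r_0=0,\qquad
r_{j+1}=\lfloor a_jL_j/M^3\rfloor,\quad L_{j+1}=a_jL_j+r_{j+1}.
\]
Then $a_jL_j\le L_{j+1}\le(1+M^{-3})a_jL_j$, and
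$L_j/(3M^3)\le r_j\le L_j/M^3$ for $j\ge1$.

A \emph{group} is a set of consecutive gaps of one class that are scheduled to
be merged. Groups are disjoint, and a gap in no group is \emph{free}. A
\emph{run} is a maximal sequence of consecutive free gaps of one class. An end
of a run is \emph{walled} unless the gap just beyond it exists and has a smaller
class.

For ordinary $j$, a sequence of gaps of class $j$ is \emph{full} if it has at
least two members. For special $j$, it is full if its total capacity exceeds
$(M-1)L_j$. Thus ordinary classes pair gaps regardless of their lengths, and the
occasional special class repacks them to recover unused space.

\subsection{Algorithm description}

Initially $D=0$ and both permanent markers have $\lo=\hi=0$. The one gap is
free, with class $0$ and capacity $0$. There are two operations.

A \emph{tick} increases $D$ by one.

An \emph{insertion} of $(z,\omega)$ finds the open gap $G=(u,w)$ that contains
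$z$. Let $j$ be its class, and let $a=\lo(u)$ and $b=\hi(w)$. We then add
$\omega$ to $\lo$ and $\hi$ of $w$ and of all later markers, which lengthens $G$
by $\omega$. If still $\len(G)\le\capa(G)$, we discard $z$. Otherwise we
\emph{cut} $G$ by putting four markers between $u$ and $w$, written here as
$(\key,\lo,\hi)$:
\[
(\key(u),a,b),\quad(z,a,b),\quad(z,a+\omega,b+\omega),\quad
(\key(w),a+\omega,b+\omega).
\]
Let $i$ be the largest index in $\{1,\ldots,j\}$ with $b-a+L_i\le D$, or $0$ if
there is none. The five new gaps are as follows.
\begin{itemize}
\item The first and fifth have class $j$ and capacity equal to their length.
Their lengths sum to the length of $G$ before the insertion.
\item The second and fourth, which are the only open ones, have length $0$,
class $i$, and capacity $r_i$.
\item The third has length and capacity $\omega$. Its class is the least
$j'\ge i$ with $L_{j'}\ge\omega$.
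\end{itemize}
If $G$ was free, all five are free. If $G$ was in a group, that group is
\emph{split} into a left group ending with the first new gap and a right group
starting with the fifth. The middle three gaps are free. The \emph{size} of the
cut is $\max\{L_j,L_{j'}\}$.

After each operation we apply the following rules until none applies, always
working at the lowest possible class $j$. The summary is then \emph{settled}.
\begin{description}
\item[Pack.] If a run is full and has a walled end, make a group of the shortest
full sequence at that end.
\item[Close.] If a run is not full and both of its ends are walled, make it a
group.
\item[Seed.] For a gap $G$ of class $j$ let $\theta(G)=\base(G)+(1+1/M)L_j$. If
$G$ lies in a run with no walled end and $D\ge\theta(G)$, make $\{G\}$ a group.
\item[Merge.] If a group of class $j$ extends from $u$ to $w$ and
$D\ge\base(u,w)+L_{j+1}$, delete the markers between $u$ and $w$. The group
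becomes a free gap of class $j+1$ and capacity $\len(u,w)+r_{j+1}$.
\end{description}
This terminates, since a free gap joins a group only once, and a merge raises
the class to one whose scale is at most $D$.

\begin{lemma}\label{lem:inv}
At all times the list is monotone and satisfies \eqref{eq:valid}. Moreover:
\begin{enumerate}
\item[(a)] a gap of class $j$ has $\len\le\capa\le\min\{L_j,\len+r_j\}$;
\item[(b)] a group of class $j$ has total capacity at most $a_jL_j$;
\item[(c)] an open gap $(u,w)$ has $\base+\capa\le D$, and hence
$\hi(w)-\lo(u)\le D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Before an insertion, $a\le W({<}z)\le b$. Together with the bounds for $u$ and
$w$, this gives \eqref{eq:valid} and monotonicity for the new markers. They all
have $\Delta=b-a$, which is at most $D$ by (c). The choice of $i$ then gives (c)
for the new open gaps. Part (a) holds for new gaps by their definitions, and a
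split does not increase the capacity of a group. A sequence that is not full has
capacity at most $(a_j-1)L_j$, so the first three rules respect (b). Finally,
(b) shows that a merged gap has capacity at most $L_{j+1}$, which gives (a) and
(c) for it.
\end{proof}

The \emph{cost} of a sequence of operations is the sum, over its ticks, of the
number of inner markers present just before the tick. The rest of this section
proves the following bound.

\begin{theorem}\label{thm:cost}
Consider any sequence of insertions and $D^*\ge1$ ticks. Let $n$ be at least
$D^*$ and at least the total inserted weight. Let
$H=\sum\omega\,(\log(D^*/\omega))^+$, summed over the insertions. Then the cost
is at most $(1+O(1/M))H+O(M^7n)$.
\end{theorem}

Let $J$ be the least index with $L_J\ge D^*$, so that $L_J\le M^3n$. For the
analysis we append further ticks until every gap has class at least $J$. This
does happen: in a settled summary, Pack and Close have put every gap of the
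lowest class into a group, and every group is eventually merged. All counts
below refer to the extended sequence.

\subsection{Counting imperfect groups}

Call a group \emph{perfect} if it is made by Pack and never split. We first show
that the other groups are rare. Let $C_j$ be the number of cuts of size at least
$L_j$, and let $S_j$ be the number of applications of Seed at class $j$.

\begin{lemma}\label{lem:cuts}
The sizes of all cuts sum to at most $3M^3n$. Hence $\sum_jL_jC_j\le6M^3n$.
\end{lemma}
\begin{proof}
Consider a cut of $G$, with $j,j',\omega$ as above. Let $\mu\ge\omega$ be the
total weight that landed in $G$ during its life, including the last item. An
open gap starts with $\capa-\len=r_j$, so $\mu>r_j$. This gives
$L_j\le3M^3\mu$, also when $j=0$. If $j'>j$, then $L_{j'-1}<\omega$ and so
$L_{j'}\le2M\mu$. Each item lands in one gap and each gap is cut at most once,
which proves the first claim. The second follows from $L_{j+1}\ge2L_j$.
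\end{proof}

A \emph{$j$-room} is a maximal sequence of consecutive gaps, each of which
either has class below $j$ or is free of class $j$. An end of a run of class $j$
is walled exactly when it is an end of the run's $j$-room. At class $j$, Pack
shortens or removes a $j$-room, Close removes one, and Seed divides one in two.
No other application of a rule changes the extent of a $j$-room.

A cut of size less than $L_j$ does not change these extents either. A larger cut
increases the number of $j$-rooms by at most two. Such a cut can only divide an
existing room or create rooms whose end markers are among the four new markers.

\begin{lemma}\label{lem:seeds}
$\sum_jL_j(S_j-1)^+\le24M^4n$.
\end{lemma}
\begin{proof}
Arrange all markers ever created in one \emph{history list}, by placing the four
markers of each cut immediately after $u$. This order agrees with the actual
list at all times. Let $A$ be the sum of $(\Delta(v')-\Delta(v))^+$ over
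consecutive markers $v,v'$ of the final history list. A cut of a gap of class
$j$ increases this sum by at most $b-a-\Delta(u)=b-\hi(u)$, which lies in
$[0,2L_j]$. So $A\le6M^3n$ by lemma \ref{lem:cuts}. We will show that every seed
marks a deep valley of $\Delta$ in the history list.

Suppose Seed is applied to a gap $G$ of class $j$ at level $D$. Some endpoint
$p$ of $G$ has
\[
\Delta(p)\le D-L_j-L_j/M .
\]
Call it the \emph{low marker} of this seed. The part of the $j$-room to the left
of $G$ contains a gap of class below $j$. Take one whose class $i$ is least. If
it were free, its run would have two walled ends, and Pack or Close would apply
at class $i<j$. So it is in a group, and Merge does not apply to that group. One
end marker of the group therefore has $\Delta>D-L_{i+1}\ge D-L_j$. The same
holds to the right of $G$. Thus, on each side of $p$, the room has a marker with
$\Delta>D-L_j$.

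Just after this seed, $p$ is not strictly inside any $j$-room. By the way rooms
change, it never again lies strictly between the end markers of a $j$-room in
the history list. Now take a later seed at class $j$, with level $D'\ge D$ and
low marker $p'$. Its room has a marker with $\Delta>D'-L_j$ on each side of
$p'$, and neither of these can be $p$. Hence $p\ne p'$, and strictly between
them lies a marker whose $\Delta$ exceeds both $\Delta(p)$ and $\Delta(p')$ by
more than $L_j/M$.

Define a \emph{peak} to be a pair $(\tau,I)$, where $\tau\ge1$ is an integer and
$I$ is a maximal interval of the history list on which $\Delta\ge\tau$. Its
\emph{height} is $\max_I\Delta-\tau$. The first marker has $\Delta=0$, so
counting peaks by their left ends shows that there are exactly $A$ of them.

Fix an integer $0\le k\le L_j/M$. Between two consecutive low markers of class
$j$, take a marker $v$ with the largest $\Delta$. The peak with
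$\tau=\Delta(v)-k$ that contains $v$ lies strictly between the two low markers
and has height $k$. So there are at least $S_j-1$ peaks of height $k$. The
ranges $(L_j/2M,L_j/M]$ are disjoint, and each contains at least $L_j/4M$
integers. Therefore $\sum_j(S_j-1)^+L_j/4M\le A$.
\end{proof}

Put $Y_j=1+S_j+C_j$. The two lemmas and $L_J\le M^3n$ give
\begin{equation}\label{eq:Y}
\sum_{j\le J}L_jY_j=O(M^4n).
\end{equation}
Counting rooms shows that Close is applied at most $1+S_j+2C_j$ times at class
$j$. Seed makes $S_j$ groups of class $j$, and splits make at most $2C_j$. Hence
\emph{at most $4Y_j$ imperfect groups of class $j$ are merged}. Cuts create at
most $5C_{j+1}\le5Y_j$ gaps of class $j+1$. Hence \emph{all but at most $9Y_j$
gaps of class $j+1$ come from perfect groups}.

\subsection{Cost analysis}

Let $N_j$ be the number of gaps of class $j$ ever created, and let $V_j=L_jN_j$.
\emph{Epoch} $k$ consists of the classes $j\le J$ with $kM^2\le j<(k+1)M^2$. Let
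$U$ be the sum, over the nonempty epochs, of the largest $V_j$ in the epoch.
Then $\sum_{j\le J}V_j\le M^2U$.

\begin{lemma}\label{lem:U}
$U\le(1+O(1/M))H/M^2+O(M^5n)$.
\end{lemma}
\begin{proof}
We have $V_0\le5L_0Y_0$. For ordinary $j$ there are at most $N_j/2$ perfect
groups, so
\[
V_{j+1}\le(1+M^{-3})V_j+O(L_jY_j).
\]
Let $n_j$ be the total weight of the items with $\omega\le L_j$. The total
length of the gaps of class at most $j$ grows only by the weights of these
items, and a merge at class $j$ removes the length of its group. So the groups
merged at class $j$ have total length at most $n_j$. By lemma \ref{lem:inv}(a)
they have total capacity at most $n_j+M^{-3}V_j$. For special $j$, a perfect
group has capacity above $(M-1)L_j$, and so
\[
V_{j+1}\le(1+2/M)\,n_j+2M^{-3}V_j+O(ML_jY_j).
\]
Within an epoch the factors $1+M^{-3}$ multiply to at most $e^{1/M}$. Summing
over epochs and using \eqref{eq:Y},
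\[
U\le e^{1/M}\Bigl((1+2/M)\sum_{\text{special }j<J}n_j+2M^{-3}U+O(M^5n)\Bigr).
\]
An item of weight $\omega$ is counted in this sum once for each special $j$ with
$\omega\le L_j<D^*$. There are at most $1+(\log(D^*/\omega))^+/M^2$ such $j$. So
the sum is at most $n+H/M^2$, and solving for $U$ proves the lemma.
\end{proof}

Next we need a crude bound on how long a marker can wait.

\begin{lemma}\label{lem:age}
At every moment, an endpoint $v$ of a gap $G$ of class $j$ has
$D-\Delta(v)\le2L_{j+1}$.
\end{lemma}
\begin{proof}
We first prove the strict inequality in a settled summary, by induction on $j$.
\begin{itemize}
\item Suppose $G$ is in a group from $u$ to $w$. Merge does not apply, so
\eqref{eq:lip} gives $\Delta(v)\ge\base(u,w)-\len(u,w)>D-2L_{j+1}$.
\item Suppose $G$ is in a full run. Neither Pack nor Seed applies, so
$D<\theta(G)\le\Delta(v)+3L_j$.
\item Otherwise the run of $G$ has length at most $L_{j+1}-L_j$. Close does not
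apply, so some end marker $v'$ of the run is an endpoint of a gap of lower
class. By induction $D-\Delta(v')<2L_j$. By \eqref{eq:lip},
$\Delta(v')-\Delta(v)\le2(L_{j+1}-L_j)$.
\end{itemize}
All these values of $D-\Delta(v)$ are integers, so the weak inequality holds
after a tick.

After a cut, each old marker still touches gaps of the same classes as before.
The new markers have $\Delta\ge\Delta(u)$, which gives the bound for the class
of the gap that was cut. If $i$ is less than that class, then
$D-(b-a)<L_{i+1}$ by the choice of $i$. Finally, the rules can only raise the
classes of the gaps that a surviving marker touches.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:cost}]
The \emph{lifetime} of an inner marker $v$ is the number of the original $D^*$
ticks at which it is present. The cost is the sum of the lifetimes. The marker
is created at a level at least $\Delta(v)$. So if it is deleted at level $D$,
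its lifetime is at most $D-\Delta(v)$. By lemma \ref{lem:age}, this is at most
$2L_{j+1}$ if the deletion is by a merge at class $j$. We divide the markers
into three kinds.

\emph{Markers not deleted at a class below $J$.} The number of gaps of class at
least $J$ rises by at most $N_J+5C_J$ in total. It falls by one for each marker
deleted at such a class, and at the end it exceeds the number of inner markers.
So there are at most $N_J+5C_J$ markers of this kind. Each has lifetime at most
$D^*\le L_J$, for a total of $O(U+M^4n)$.

\emph{Markers deleted at a class $j<J$ that is special, or from an imperfect
group.} A special class deletes at most $N_j$ markers, at cost $O(MV_j)$. The
imperfect groups of an ordinary class delete at most $4Y_j$ markers, at cost
$O(L_jY_j)$. The total is $O(MU+M^4n)$.

\emph{Markers deleted from a perfect group of an ordinary class $j<J$.} Such a
group is a pair $G_1=(u,v)$, $G_2=(v,w)$, and merging it creates $G=(u,w)$. Call
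a gap that arises in this way \emph{regular}. For any gap $F=(u',w')$, let
$c(F)$ be the level at its creation, and put
\[
x(F)=(c(F)-\theta(F))^+,\qquad d(F)=\Delta(w')-\Delta(u').
\]

By \eqref{eq:lip}, $\base(G)\ge\base(G_i)-L_j$, and therefore
$\theta(G)\ge\theta(G_i)+1$ for $i=1,2$. Suppose a tick starts from level $D$
while both $G_1$ and $G_2$ exist. If they are already grouped, then
$D<\base(G)+L_{j+1}$. If not, they lie in a full run, and $D<\theta(G_1)$
because neither Pack nor Seed applies. In both cases $D+1\le\theta(G)$. Hence
$c(G)\le\max\{\theta(G),c(G_1),c(G_2)\}$, and so
\[
x(G)\le\max\{x(G_1),x(G_2)\}.
\]

For a gap $F$ of class $i$ define $Q(F)=(d(F)^2+x(F)^2)/L_i$. Since
$d(G)=d(G_1)+d(G_2)$ and $L_{j+1}\ge2L_j$,
\[
Q(G_1)+Q(G_2)-Q(G)\ge\frac{(d(G_2)-d(G_1))^2+x(G)^2}{L_{j+1}} .
\]
Now use the inequality $y\le L/M+My^2/L$ twice, with $L=L_{j+1}$. The lifetime
of $v$ is at most
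\begin{align*}
c(G)-\Delta(v)&\le(1+1/M)L_{j+1}+x(G)+\tfrac12\bigl(d(G_2)-d(G_1)\bigr)\\
&\le(1+3/M)L_{j+1}+M\bigl(Q(G_1)+Q(G_2)-Q(G)\bigr).
\end{align*}

We sum this over the regular gaps $G$. The first terms contribute at most
$(1+3/M)M^2U$. The second terms telescope to at most $M\sum Q(F)$, where $F$
ranges over the nonregular gaps of ordinary classes below $J$. Such a gap of
class $i$ has $Q(F)=O(L_i)$ by \eqref{eq:lip} and lemma \ref{lem:age}. The first
classes of the epochs therefore contribute $O(U)$ to $\sum Q(F)$. Any other
class $i$ has at most $9Y_{i-1}$ nonregular gaps and has $L_i\le3L_{i-1}$. These
classes contribute $O(M^4n)$ by \eqref{eq:Y}.

Altogether the cost is at most $(1+O(1/M))M^2U+O(M^5n)$. Lemma \ref{lem:U}
completes the proof.
\end{proof}

\section{An online summary}\label{sec:online}

We now thin the stream before it reaches the weighted summary. The thinning is
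that of Karnin, Lang, and Liberty \cite{KLL}: a sampler followed by halving
buffers of geometrically varying sizes. Halving buffers go back to Munro and
Paterson \cite{MP}, and their randomized form to Agarwal et al.\ \cite{ACHPWY}.
Theorem \ref{thm:cost} charges less per unit weight for heavy items. We can
therefore keep a single weighted summary forever and simply raise the weights as
the stream grows.

\subsection{Algorithm description}

Let $k$ and $m$ be the least powers of two with
\[
k\ge2/\ep,\qquad m\ge64M^2\ep^{-1}\ln(4/\delta).
\]
If $\delta=0$ we take $m=\infty$. Phase $0$ consists of timesteps $t\le m$. In
it, each item is inserted into the weighted summary with weight $1$.

Phase $p\ge1$ consists of timesteps $2^{p-1}m<t\le2^pm$. Let
$h=\min\{p,\log k\}$. From each successive block of $2^{p-h}$ items we choose one
uniformly. At the end of the block we pass it, with weight $2^{p-h}$, to buffer
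$h$.

For $1\le i\le h$, buffer $i$ has room for $k_i=k/2^{\lfloor i/2\rfloor}\ge2$
items of weight $2^{p-i}$. When it fills, we sort it and toss a coin to select
the odd or the even positions. The selected items go to buffer $i-1$ with
doubled weight, and buffer $i$ is emptied. Here ``buffer $0$'' means the
weighted summary. Buffer $i$ receives $2^{i-1}m$ items during the phase. This is
a multiple of $k_i$, so all buffers are empty when the phase ends.

Write the bound of theorem \ref{thm:cost} as $\alpha H+\beta n$, with
$1\le\alpha=1+O(1/M)$ and $1\le\beta=O(M^7)$. Put $\ep'=(1-1/M)\ep$,
$K=8\ep m$, and
\[
s(D)=\frac{\alpha\log\min\{D+1,K\}+3\alpha+2\beta}{2\ep'} .
\]
After each insertion we tick as long as there are more than $s(D)$ inner
markers. We also store the minimum and maximum of the stream.

To answer a query $\rho$, let $E=\lceil D/2\rceil$. For each key $y$ in the list
or the buffers, let $f(y)$ be the value of $\lo$ at the last marker with key at
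most $y$, plus the weight of the buffered items that are at most $y$. Take the
least such $y$ with $f(y)\ge\rho-E$, or $y=+\infty$ if there is none. Return
$y$, with $-\infty$ and $+\infty$ replaced by the minimum and maximum of the
stream.

\subsection{Error analysis}

\begin{lemma}\label{lem:level}
At every time $t$, either $D=0$ or $D+1\le2\ep't$. In particular the ticking
stops, and $E\le\ep't$.
\end{lemma}
\begin{proof}
Consider a tick at time $t$, in phase $p$, that raises the level to $D$. By
induction $D\le\max\{1,2\ep t\}$, so $D\le t$ and $D\le2^{p+1}\ep m$. The
inserted weight is at most $t$, so theorem \ref{thm:cost} applies with $n=t$.

Clearly $H\le t\log D$. Items inserted in phase $i$ have weight $2^i$, and the
first $i+1$ phases have total weight $2^im$. So we also have
\[
H\le t\log(2\ep m)+\sum_{i<p}2^im\le t\log K .
\]
With $\mu=\log\min\{D,K\}$, the cost is thus at most $t(\alpha\mu+\beta)$.

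On the other hand, $\min\{i,K\}\ge(i/D)\min\{D,K\}$ for $i\le D$, and
$D!\ge(D/4)^D$. Since $\mu\le D$, the cost is at least
\[
\sum_{i=0}^{D-1}s(i)\ge\frac{\alpha D(\mu-2)+(3\alpha+2\beta)D}{2\ep'}
\ge\frac{(D+1)(\alpha\mu+\beta)}{2\ep'} .
\]
Comparing the two bounds gives $D+1\le2\ep't$.
\end{proof}

Fix a time $t$. Let $Z$ be the weighted set of all items that have been inserted
into the weighted summary or are now in a buffer. Define $Z({\le}x)$ and
$Z({<}x)$ as we did for $W$.

\begin{lemma}\label{lem:thin}
For each fixed $x$, $P\bigl(|Z({\le}x)-R(x,X_t)|>\ep t/M\bigr)\le\delta/2$.
\end{lemma}
\begin{proof}
In phase $0$ there is no error. In phase $p\ge1$, the unfinished block has fewer
than $2^p<2t/m\le\ep t/2M$ items. The rest of the error is a martingale with one
step for each completed block and each halving.

A halving of buffer $i$ in phase $p$ changes the error by at most $2^{p-i}$, and
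the phase has $2^{i-1}m/k_i$ such halvings. The sampler causes no error if
$h=p$. Otherwise $2^h=k$, and each of its $2^{h-1}m$ blocks changes the error by
at most $2^{p-h}$. The squares of these bounds sum to at most
\[
\frac{4^pm}{2k}\Bigl(1+\sum_{i\ge1}2^{-\lceil i/2\rceil}\Bigr)
=\frac{3\cdot4^pm}{2k} .
\]
Over all phases so far they sum to at most $2\cdot4^pm/k\le8t^2/(mk)$. By
Azuma's inequality, the martingale exceeds $\ep t/2M$ in absolute value with
probability at most $2\exp(-\ep^2mk/64M^2)\le\delta/2$.
\end{proof}

\begin{lemma}
The algorithm is an $(\ep,\delta)$-summary.
\end{lemma}
\begin{proof}
Let $y$ be the key selected for the query $\rho$. If $y\ne+\infty$, then
$Z({\le}y)\ge f(y)\ge\rho-E$. If $y\ne-\infty$, let $y'$ be the preceding key in
the list or the buffers. Some open gap $(u,w)$ has $\key(u)\le y'<y\le\key(w)$.
By \eqref{eq:valid} and lemma \ref{lem:inv}(c),
\[
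Z({<}y)\le f(y')+D\le\rho+E-1 .
\]

Let $x^+$ and $x^-$ be the items of ranks $\rho+\lfloor\ep t\rfloor$ and
$\rho-\lfloor\ep t\rfloor-1$ in $X_t$, when these exist. If the answer has rank
above $\rho+\ep t$, then $x^+<y$, so $Z({\le}x^+)\le\rho+E-1$. If it has rank
below $\rho-\ep t$, then $y\le x^-$, so $Z({\le}x^-)\ge\rho-E$. In either case,
one of these two fixed items has an error of at least
$\lfloor\ep t\rfloor+1-E$. This exceeds $\ep t/M$ by lemma \ref{lem:level}.
Lemma \ref{lem:thin} and the union bound finish the proof.
\end{proof}

\subsection{Space complexity}

The buffers hold at most $\sum_ik_i\le3k=O(1/\ep)$ items, and the sampler and
the two extremes account for three more. The list has at most $s(D)$ inner
markers between insertions, and at most four more during one. By lemma
\ref{lem:level} and the choice of $m$,
\[
\log\min\{D+1,K\}\le\log(2+\Lambda_t)+O(\log M).
\]
Substituting this into $s(D)$ gives the size claimed in theorem
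\ref{thm:upper}, for every outcome of the coins. Each marker and gap carries a
constant number of fields of $O(\log Mt)$ bits, which gives the bound in words.
When $\delta=0$ the algorithm stays in phase $0$ and tosses no coins. This
proves theorem \ref{thm:upper}.

\section{A matching lower bound}\label{sec:lower}

As in \cite{HT,CV}, we build two streams that the summary cannot tell apart, and
drive apart the ranks of corresponding items. Our adversary is not recursive. It
keeps inserting in one place, and moves only when the gain is a fixed fraction
of the length of the stretch of discarded items that it exploits. It also has
many choices at every step, which lets us handle large values of $\delta$.

\subsection{Adversary description}

Fix a summary of size $s$, and for now fix its coins. For an integer $T\ge4$ put
\[
B=\lceil1/\ep\rceil,\qquad N=BT,\qquad \eta=2\sqrt\ep\le\tfrac12,\qquad
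q=\lceil B/200T^3\rceil .
\]
Each stream consists of $T$ batches of $B$ items. A batch arrives in increasing
order and is placed consecutively in one \emph{slot}. Slot $i$ lies above
exactly $i$ of the earlier items.

We build streams $\pi$ and $\pi'$ together, and identify items that have the
same arrival time. Let $R(v)$ and $R'(v)$ be the current ranks of $v$ in the two
streams. A pair of slots $(i,i')$ is \emph{safe} if, for every stored item $v$,
we have $R(v)\le i$ exactly when $R'(v)\le i'$. If every batch is placed at a
safe pair, all comparisons have the same outcomes in both streams. The summary
then stores the same items and gives the same answers in both.

Start with $i_0=\ell_0=0$. In round $j=1,\ldots,T$, we place a batch at the pair
$(i_{j-1},i_{j-1}+\ell_{j-1})$ and give each of its items the \emph{label}
$\Delta(v)=\ell_{j-1}$. After the summary has processed the batch, we choose
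$\ell_j$ and $i_j$ as follows.

A \emph{hole} $I$ is a nonempty interval of consecutive items, in the sorted
order of $\pi$, none of which is stored. It need not be maximal. Let $\Delta(I)$
be its least label. For an integer $d>\ell_{j-1}$, slot $i$ is \emph{$d$-good}
if some hole $I$ that starts at rank $i+1$ satisfies
\[
\Delta(I)+|I|\ge d\qquad\text{and}\qquad\eta|I|\le d-\ell_{j-1}.
\]
If some $d$ has at least $q$ good slots, let $\ell_j$ be the largest such $d$,
and let $i_j$ be any $\ell_j$-good slot. Otherwise let $\ell_j=\ell_{j-1}$, and
let $i_j$ be any of the slots $i_{j-1},\ldots,i_{j-1}+B$. In both cases there
are at least $q$ choices for $i_j$.

\begin{lemma}\label{lem:safe}
Every pair $(i_j,i_j+\ell_j)$ is a safe pair of slots.
\end{lemma}
\begin{proof}
Add an imaginary stored item that is largest in both streams. We maintain two
further invariants.
\begin{enumerate}
\item[(a)] A real stored item $v$ has $R'(v)=R(v)+\Delta(v)$.
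\item[(b)] If $w$ is stored and $y$ is any item with $R(y)<R(w)$, then
$R'(w)>R(y)+\Delta(y)$.
\end{enumerate}
Discarding items preserves both. Suppose a batch is placed at a safe pair
$(i,i+\ell)$. The two ranks of a stored item shift together, so (a) is
preserved. For (b) there are three cases. If $y$ and $w$ are old and $y$ shifts,
then $w$ shifts too. If $w$ is new, then $R'(w)=R(w)+\ell$ and
$\ell\ge\Delta(y)$. If only $y$ is new, then $R'(w)>i+\ell+B\ge R(y)+\ell$.

If $\ell_j=\ell_{j-1}$, the next pair occupies the same position relative to the
latest batch in both streams, so it is safe. Otherwise let $I$ be the hole that
makes $i_j$ good. A stored $v$ with $R(v)\le i_j$ has $R'(v)\le i_j+\ell_j$ by
(a). A stored $w$ with $R(w)>i_j$ lies above the last item of $I$, so (b) gives
$R'(w)>i_j+|I|+\Delta(I)\ge i_j+\ell_j$. Applied to the imaginary item, this
also shows that slot $i_j+\ell_j$ exists.
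\end{proof}

\subsection{Space analysis}

\begin{lemma}\label{lem:space}
Let $h=\lfloor\log(T/\log T)\rfloor$. If $\ell_T\le2\ep N$ for some sequence of
choices, then
\[
s\ge\frac{(1-4\sqrt\ep)h-5}{2\ep}.
\]
\end{lemma}
\begin{proof}
We may assume $s+1\le B\log T$, since otherwise the claim is immediate. Note
that $B\le3/(2\ep)$, so $\ell_T\le3T$.

First, the labels vary little. Let $V$ be their total variation along the sorted
order of $\pi$. If $\ell_j=\ell_{j-1}$, the next batch does not change $V$.
Otherwise it has the largest label so far, and it is placed next to an item with
label at least $\ell_j-|I|$. It then increases $V$ by at most
$2|I|\le2(\ell_j-\ell_{j-1})/\eta$. So at the end
$V\le2\ell_T/\eta\le2\sqrt\ep N$.

Second, few holes are long. After round $j$, call a hole $I$ \emph{long} if
$\Delta(I)+(1-\eta)|I|>\ell_j$. The slot just before a long hole is $d$-good for
$d=\Delta(I)+|I|$, and $\ell_j<d\le\ell_j+|I|$. Each $d>\ell_j$ has at most
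$q-1$ good slots. So long holes of length at most $14T$ have at most $14T(q-1)$
starting points. Every hole of length at least $7T$ is long, so every long hole
can be partitioned into long holes of length at most $14T$. Hence any disjoint
long holes after round $j$ have total length at most $196T^2(q-1)\le B/T$.

For an item $v$ that is discarded in round $j(v)$, define
$\lambda(v)=\ell_{j(v)}-\Delta(v)\ge0$. This is the sum of $\ell_j-\ell_{j-1}$
over the rounds in which $v$ is present. At most $s+B$ items are present during
a round, so
\begin{equation}\label{eq:life}
\sum_v\lambda(v)\le(s+B)\ell_T\le2\ep N(s+B).
\end{equation}

The items stored at the end divide the sorted order of $\pi$ into at most $s+1$
intervals. On each interval build a Cartesian tree \cite{V}: the root is the
item discarded last, with ties broken arbitrarily, and we recurse on both sides.
Let $I(v)$ be the set of items in the subtree of $v$. It is a hole after round
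$j(v)$. If it is not long at that time, then
\[
\lambda(v)\ge(1-\eta)|I(v)|-\bigl(\Delta(v)-\Delta(I(v))\bigr).
\]

Consider the nodes $v$ of depth $k$, where roots have depth $0$. Their intervals
$I(v)$ are disjoint and cover at least $N-(s+1)2^k$ items. The long ones cover
at most $B$ items over all $T$ rounds. The differences $\Delta(v)-\Delta(I(v))$
sum to at most $V$. So the nodes of depth $k$ contribute at least
\[
(1-4\sqrt\ep)N-(s+1)2^k-B
\]
to $\sum_v\lambda(v)$. Sum over $0\le k<h$, using $(s+1)2^h\le N$ and $hB\le N$.
We get $\sum_v\lambda(v)\ge((1-4\sqrt\ep)h-2)N$. Together with \eqref{eq:life}
and $B\le3/(2\ep)$, this proves the lemma.
\end{proof}

\subsection{Failure probability}

\begin{proof}[Proof of theorem \ref{thm:lower}]
Take $T=\lfloor\Lambda/(5\ln\Lambda)\rfloor$. For large $\Lambda$ we have
$N\le n$ and $h\ge\log\Lambda-2\log\log\Lambda-O(1)$. It is therefore enough to
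show that every $(\ep,\delta)$-summary satisfies the bound of lemma
\ref{lem:space}. Suppose one does not. Then for every setting of its coins,
every sequence of choices ends with $\ell_T\ge2\lfloor\ep N\rfloor+1$.

Fix the coins and a sequence of choices, and ask the query
$\rho=i_T+\lfloor\ep N\rfloor+1\le N$. The summary returns the same stored item
$v$ in both streams. By lemma \ref{lem:safe}, either $R(v)\le i_T$ or
$R'(v)>i_T+\ell_T$. So the answer is wrong for $\pi$ or for $\pi'$.

An \emph{instance} consists of the slots of batches $2,\ldots,T$ and a query.
There are at most $N^T$ instances, and the set of instances does not depend on
the coins. For fixed coins there are at least $q^T$ choice sequences
$(i_1,\ldots,i_T)$. The map from these sequences to $(\pi,\rho)$ is injective.
So is the map to $(\pi',\rho)$, because two sequences that first differ at $i_j$
have the same $\ell_j$. Hence every setting of the coins fails on at least
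$q^T/2$ instances. By averaging, some fixed instance has failure probability at
least
\[
\tfrac12(q/N)^T\ge\tfrac12(200T^4)^{-T}>e^{-\Lambda}\ge\delta
\]
when $\Lambda$ is large. This is a contradiction.
\end{proof}

\section{Discussion}\label{sec:disc}

Our summary has the same outline as those of \cite{MRL,FO,KLL}: thin the stream
at random, then summarize it deterministically. Two changes remove the constant
factors. Felber and Ostrovsky, and Karnin, Lang, and Liberty, handle an unknown
stream length by running several deterministic summaries side by side, whereas
we run one. In place of the Greenwald--Khanna summary, we use one that merges
almost all gaps in pairs, at almost the earliest possible level.

Both bounds estimate the same quantity, the total lifetime of the stored items
measured in units of rank uncertainty. Deletions form a binary forest, and the
total lifetime is essentially the path length of that forest. This is why the
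logarithm has base two. The factor $\frac12$ appears because error $\ep n$
allows an uncertainty of $2\ep n$.

Theorem \ref{thm:main} also holds when all queries at a given time must be
correct simultaneously, provided that $\delta\le\ep$. To see this, run the
summary with error $(1-1/M)\ep$ and failure probability $\ep\delta/2M$, and
round each query down to a grid that starts at $1$ and has spacing
$\lfloor\ep t/M\rfloor+1$. The grid has at most $2M/\ep$ points, so the union
bound applies, and $\log\Lambda$ grows by only $O(\log M)$.

We have not determined the second-order term, or the leading constant when $\ep$
or $\delta$ is held fixed. We have also not optimized the update time or the
additive term $O(M^7/\ep)$. That term is large, so the improvement in the upper
bound is an asymptotic one.

\begin{thebibliography}{99}

\bibitem{ACHPWY} P.~K. Agarwal, G.~Cormode, Z.~Huang, J.~M. Phillips, Z.~Wei,
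and K.~Yi. Mergeable summaries. \emph{ACM Transactions on Database Systems},
38(4), 2013.

\bibitem{AJPS} S.~Assadi, N.~Joshi, M.~Prabhu, and V.~Shah. Generalizing
Greenwald--Khanna streaming quantile summaries for weighted inputs. In
\emph{ICDT}, 2023. arXiv:2303.06288.

\bibitem{CV} G.~Cormode and P.~Vesel\'y. A tight lower bound for
comparison-based quantile summaries. In \emph{PODS}, 2020. arXiv:1905.03838.

\bibitem{FO} D.~Felber and R.~Ostrovsky. A randomized online quantile summary in
$O(\frac1\ep\log\frac1\ep)$ words. \emph{Theory of Computing}, 13(14), 2017.
Preliminary version in \emph{RANDOM}, 2015. arXiv:1503.01156.

\bibitem{GK} M.~Greenwald and S.~Khanna. Space-efficient online computation of
quantile summaries. In \emph{SIGMOD}, 2001.

\bibitem{GSWY} E.~Gribelyuk, P.~Sawettamalya, H.~Wu, and H.~Yu. Simple \&
optimal quantile sketch: combining Greenwald--Khanna with Khanna--Greenwald. In
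\emph{PODS}, 2024. doi:10.1145/3651610.

\bibitem{GSW} M.~Gupta, M.~Singhal, and H.~Wu. Optimal quantile estimation:
beyond the comparison model. In \emph{FOCS}, 2024. arXiv:2404.03847.

\bibitem{HT} R.~Y.~S. Hung and H.~F. Ting. An $\Omega(\frac1\ep\log\frac1\ep)$
space lower bound for finding $\ep$-approximate quantiles in a data stream. In
\emph{FAW}, 2010.

\bibitem{KLL} Z.~Karnin, K.~Lang, and E.~Liberty. Optimal quantile approximation
in streams. In \emph{FOCS}, 2016. arXiv:1603.05346.

\bibitem{MRL} G.~S. Manku, S.~Rajagopalan, and B.~G. Lindsay. Random sampling
techniques for space efficient online computation of order statistics of large
datasets. In \emph{SIGMOD}, 1999.

\bibitem{MP} J.~I. Munro and M.~S. Paterson. Selection and sorting with limited
storage. \emph{Theoretical Computer Science}, 12(3), 1980.

\bibitem{V} J.~Vuillemin. A unifying look at data structures.
\emph{Communications of the ACM}, 23(4), 1980.

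\end{thebibliography}

\end{document}
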